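\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,stmaryrd}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\gap}{\text{\tt gap}}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\sw}{{\textsc{sw}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

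\begin{document}

\title[Potts Glauber dynamics at a discontinuous transition]{Polynomial mixing of 2D Potts Glauber dynamics at a discontinuous phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $q>4$ the Potts model on $\Z^2$ has $q+1$ coexisting phases at $\beta_c(q)$, and its dynamics on the torus is exponentially slow. Gheissari and Lubetzky showed that for large $q$, a free boundary lowers the inverse gap of Swendsen--Wang dynamics on an $n\times n$ box to $\exp(n^{o(1)})$. Their method needs monotonicity and does not apply to Glauber dynamics for the spins.

We prove that for every $q>4$, Potts Glauber dynamics with free boundary conditions mixes in polynomial time. The bound is uniform over all finite subgraphs of $\Z^2$ and all couplings in $[0,\beta_c]$. It follows that in this range the Glauber and Swendsen--Wang gaps agree up to a polynomial factor under every boundary condition. We also obtain polynomial mixing at $\beta_c$ under monochromatic and Dobrushin boundary conditions, and stretched exponential relaxation in the infinite-volume disordered phase. The main idea is to read the parafermionic identity as a bound on covariances in terms of the Dirichlet form.
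\end{abstract}

\maketitle

\section{Introduction}

The $q$-state Potts model on a finite graph $G=(V,E)$ with couplings $\beta_e\ge0$ gives a coloring $\sigma\in[q]^V$ a probability proportional to $\exp[\sum_{e=xy}\beta_e\one\{\sigma_x=\sigma_y\}]$. On $\Z^2$ with constant couplings, its phase transition is at $\beta_c=\log(1+\sqrt q)$. The transition is continuous for $q\le4$~\cite{DST} and discontinuous for $q>4$~\cite{DGHMT}, in which case a disordered phase coexists at $\beta_c$ with $q$ ordered ones.

In Glauber dynamics, each vertex resamples its color at rate $1$ given all the other colors. This is the standard model for the evolution of the system in time. Swendsen--Wang dynamics is a sampling algorithm that recolors whole clusters of the associated random cluster (FK) configuration in a single step. We write $\gap$ and $\tmix$ for the spectral gap and the total variation mixing time of Glauber dynamics, and $\gap_\sw$ for the gap of Swendsen--Wang dynamics.

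Gheissari and Lubetzky~\cite{GL} proved that at a discontinuous transition both chains need time $\exp(cn)$ to mix on the $n\times n$ torus. A free boundary should remove this bottleneck. It favors the disordered phase, and an ordered droplet, which gains no bulk free energy at $\beta_c$, should then shrink under surface tension in polynomial time. In this direction it was shown in~\cite[Theorem~3]{GL} that $\gap_\sw^{-1}\le\exp(n^{o(1)})$ on a box with free boundary conditions, for $q$ large enough. That result leaves three questions. Is the true order polynomial? Does the speed-up hold for all $q>4$? Does it hold for Glauber dynamics, which is not monotone and cannot recolor a large cluster in one step?

We answer all three affirmatively, with no restriction on the shape of the domain. Throughout, constants depend only on $q$ unless stated otherwise, including those implicit in $\lesssim$.

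\begin{maintheorem}\label{thm:free}
For every integer $q>4$ there exists $C$ such that the following holds. Let $G$ be any subgraph of $\Z^2$ on $N$ vertices, with any couplings $\beta_e\in[0,\beta_c]$. Then Glauber dynamics for the $q$-state Potts model on $G$ with free boundary conditions satisfies
\[
\gap^{-1}\lesssim N^{C}\qquad\text{and}\qquad \tmix\lesssim N^{C}\,.
\]
\end{maintheorem}

Ullrich~\cite{Ul13} showed that on graphs of bounded degree, Swendsen--Wang dynamics is never much slower than Glauber dynamics. The converse fails for $\beta>\beta_c$ (see~\cite[Theorem~4 and \S1.1]{GL}). Because Theorem~\ref{thm:free} covers arbitrary subgraphs, it yields the converse up to and including $\beta_c$. This applies also under boundary conditions for which both chains are exponentially slow.

\begin{maintheorem}\label{thm:compare}
Let $q$, $G$ and $(\beta_e)$ be as in Theorem~\ref{thm:free}, and freeze an arbitrary set of vertices in arbitrary colors. Then
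\[
N^{-1}\gap\;\lesssim\;\gap_\sw\;\lesssim\; N^{C}\gap\,.
\]
\end{maintheorem}

The next theorem treats boundary conditions that select an ordered phase, and ones that force an interface between an ordered phase and the disordered phase.

\begin{maintheorem}\label{thm:bc}
For every integer $q>4$ there exists $C$ such that Glauber dynamics at $\beta_c$ has $\gap^{-1}\lesssim N^C$ and $\tmix\lesssim N^C$ in each of the following settings:
\begin{enumerate}[(i)]
\item a set of $N$ vertices of $\Z^2$ with connected complement, all vertices of the complement having color $1$;
\item a square box with $N$ vertices, with color $1$ on an arc of its boundary and free boundary conditions elsewhere.
\end{enumerate}
\end{maintheorem}

Finally, Theorem~\ref{thm:free} controls relaxation in infinite volume. Let $\mu^0_\beta$ be the free Potts measure on $\Z^2$, which at $\beta_c$ is the disordered phase, and let $P_t$ be the semigroup of Glauber dynamics on $\Z^2$.

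\begin{maintheorem}\label{thm:infinite}
For every integer $q>4$ there exists $\alpha>0$ with the following property. For every local function $f$ there is a constant $C_f$ such that
\[
\Var_{\mu^0_\beta}(P_tf)\le C_f\exp(-t^{\alpha})\qquad\text{for all $t\ge0$ and all $0\le\beta\le\beta_c$}\,.
\]
\end{maintheorem}

\begin{remark}
A power of $N$ cannot be avoided in Theorem~\ref{thm:free}. Start the dynamics on an $n\times n$ box at $\beta_c$ from two different ordered phases. The two laws differ at the center until the boundary is felt there, so $\tmix\gtrsim n$. The exponents we obtain depend on $q$ and are far from optimal. In particular, we do not reach the order $n^2$ that motion by curvature suggests for the box.
\end{remark}

The proof of Theorem~\ref{thm:free} has two parts. The first concerns FK dynamics under Dobrushin boundary conditions. For $q>4$, the parafermionic observable has real, positive weights. Before any expectation is taken, its contour identity reads
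\[
\text{constant}\;=\;\mathcal V+\sum_f D_f\,,
\]
where $D_f$ has mean zero given all edges other than $f$, and $\mathcal V$ is a sum of increasing functions attached to the boundary. Pairing this with an increasing test function and using the FKG inequality bounds each boundary covariance by the Dirichlet form. Hence, when an endpoint of the interface is moved by one step, the dynamics returns to equilibrium in polynomial time. No recursion over scales is involved, and no estimate on the Gaussian fluctuations of the interface is needed.

The second part deals with the lack of monotonicity. We dominate a local dynamics on spins and edges by an FK dynamics whose parameters are lowered one edge at a time, starting from the fully open configuration. The domination can fail only where two distinct large clusters meet. The dominating process stays close to equilibrium throughout, so with high probability this never happens.

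\subsection{Related work}
The closest result is~\cite[Theorem~3]{GL}, described above. In~\cite{GL2}, for large $q$, the same authors proved that Swendsen--Wang dynamics is subexponential under Dobrushin boundary conditions and exponentially slow under certain mixed ones. At the continuous transition, polynomial bounds for Glauber dynamics were given in~\cite{LS} for $q=2$ and in~\cite{GL} for $q=3$.

The analogous question for the Ising model concerns low temperatures with plus boundary conditions. Martinelli~\cite{Ma} introduced the strategy of guiding an interface across the box, which we follow in spirit, and obtained a bound of $\exp(n^{1/2+o(1)})$. This was improved to $\exp(n^{o(1)})$ in~\cite{MT} and to $n^{O(\log n)}$ in~\cite{LMST}, by recursions based on the censoring inequality of~\cite{PW}. A polynomial bound was recently proved by Ganguly and Gheissari~\cite{GG}. In all of these works the spin dynamics is monotone.

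Comparisons between the Glauber, Swendsen--Wang and FK dynamics go back to Ullrich~\cite{Ul13,Ul14}. Blanca, Gheissari, Park and Zhang~\cite{BGPZ} recently bounded the gap of Potts Glauber dynamics by way of FK dynamics in the uniqueness regime, where clusters are small. The parafermionic observable is due to Smirnov~\cite{Sm}. Its real-valued form for $q>4$ was used by Beffara, Duminil-Copin and Smirnov~\cite{BDS} to locate the critical point. The local computation in \S\ref{sub:parafermion} is the classical one from these papers, and what we add is its use for the dynamics.

\section{Preliminaries}

We refer to~\cite{Gr} for the FK model and to~\cite{LP} for Markov chains. We write $\llb a,b\rrb=[a,b]\cap\Z$. Distances and diameters of vertex sets are taken in $\ell^\infty$. The colors off a vertex $v$ are denoted by $\sigma^v$, and the edge variables off an edge $e$ by $\omega^e$.

\subsection{Random cluster (FK) models}
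For $q\ge1$, a finite graph $(V,E)$ and $\bp\in[0,1]^E$, the FK measure on $\omega\in\{0,1\}^E$ is
\[
\pi_\bp(\omega)\propto q^{k(\omega)}\prod_{e}p_e^{\omega_e}(1-p_e)^{1-\omega_e}\,,
\]
where $k(\omega)$ counts the clusters of $\omega$. We identify $\omega$ with its set of open edges, and call $e$ \emph{pinned} if $p_e=1$. Given $\omega^e$, the edge $e$ is open with probability $p_e$ if its endpoints are connected in $\omega\setminus e$. Otherwise it is open with probability
\[
\hat p_e=\frac{p_e}{p_e+q(1-p_e)}\in[p_e/q,\,p_e]\,.
\]
The measure $\pi_\bp$ satisfies the FKG inequality and is stochastically increasing in $\bp$. The critical point is $p_c=\sqrt q/(1+\sqrt q)=1-e^{-\beta_c}$.

\subsubsection*{Edwards--Sokal coupling}
For integer $q$ and $p_e=1-e^{-\beta_e}$, let
\[
\nu(\sigma,\omega)\propto\prod_{e=xy}\big[(1-p_e)\one\{\omega_e=0\}+p_e\one\{\omega_e=1,\ \sigma_x=\sigma_y\}\big]\,.
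\]
Its marginals are the Potts measure and $\pi_\bp$. Given $\omega$, the clusters receive independent uniform colors. Given $\sigma$, the monochromatic edges are open independently with probabilities $p_e$. A boundary condition means conditioning on the colors of a set of \emph{frozen} vertices, and it is \emph{free} if this set is empty.

\subsubsection*{Planar duality}
Let $E$ be the set of edges that meet a finite set $V\subset\Z^2$ with connected complement, and declare all other edges open. If $\omega$ has the resulting wired FK law with parameters in $\{p_c,1\}$, then its dual has the FK law on the subgraph of the dual lattice formed by the edges dual to $E$, with corresponding parameters in $\{p_c,0\}$.

\subsubsection*{The discontinuous transition}
Let $\pi^0$ be the free FK measure on $\Z^2$ at $p_c$. It dominates $\pi_\bp$ on any finite subgraph of $\Z^2$ whenever $\bp\le p_c$. The following is the only deep fact about the model that we use.

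\begin{theorem}[\cite{DST,DGHMT}]\label{thm:decay}
For every real $q>4$ there exists $c>0$ such that $\pi^0(0\leftrightarrow\partial\llb-s,s\rrb^2)\le e^{-cs}$ for all $s\ge1$.
\end{theorem}

Suppose that the pinned edges of a subgraph $(V,E)$ of $\Z^2$ form a connected set, possibly empty, and that $p_e\le p_c$ for all other edges. Given the cluster of the pinned edges, the rest of the configuration is dominated by $\pi^0$. Hence
\begin{equation}\label{eq:detached}
\pi_\bp(\text{some cluster with no pinned edge has diameter at least }s)\le |V|e^{-cs}\,.
\end{equation}

\subsection{Dynamics and spectral gaps}
Given a probability measure and $\sigma$-fields $(\cF_i)$, the associated \emph{heat-bath chain} resamples the configuration given $\cF_i$ at rate $1$, for each $i$. It is reversible, with
\[
\cE(F)=\sum_i\E\Var(F\mid\cF_i)\,,\qquad \gap=\inf_F\frac{\cE(F)}{\Var(F)}\,.
\]
Glauber dynamics corresponds to $(\sigma^v)_v$, and \emph{FK dynamics} corresponds to $(\omega^e)_e$. A Swendsen--Wang step samples $\omega$ given $\sigma$ and then $\sigma$ given $\omega$, so its Dirichlet form is $\E_\nu\Var(F\mid\omega)$. We will often use that
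\begin{equation}\label{eq:more}
\E\Var(F\mid\cF')\le\E\Var(F\mid\cF)\qquad\text{whenever }\cF\subset\cF'\,.
\end{equation}

If the copies of a reversible chain started from any two states can be coupled to agree at time $T$ with probability at least $\frac12$, then $\gap\ge(\log2)/T$. For Glauber dynamics on $N$ vertices of $\Z^2$ with couplings at most $\beta_c$, every state has probability at least $e^{-CN}$, so $\tmix\lesssim N\gap^{-1}$. It therefore suffices to bound spectral gaps.

\subsubsection*{Grand coupling}
Give each edge a rate-$1$ Poisson clock, and each ring an independent uniform variable $U\in[0,1]$. At a ring, the edge is set to be open if and only if $U$ is at most its conditional probability of being open. This coupling of FK dynamics preserves the order of two configurations as long as their parameters, which may change with time, are ordered in the same way. In particular, the FK semigroup preserves monotonicity of functions.

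\subsubsection*{Small boxes}
The following crude bound is standard, and we apply it only to boxes of logarithmic size.

\begin{lemma}\label{lem:small}
Consider a subgraph of a rectangle in $\Z^2$ with sides at most $r$, where $r\ge1$. FK dynamics on it, with any parameters and any wiring of the boundary of the rectangle, has gap at least $e^{-Cr}$. The same holds for Glauber dynamics with couplings at most $\beta_c$ and any colors outside the rectangle.
\end{lemma}

\begin{proof}
Both $\Var(F)$ and $\E\Var(F\mid\cF_i)$ are infima of mean squares. Thus a change of measure with density in $[1/M,M]$ changes the gap by a factor of at most $M^2$. Removing the boundary condition is such a change, with $M=e^{O(r)}$. So is cutting the rectangle into two independent halves across its longer side, since this alters $k(\omega)$, or the Potts energy, by $O(r)$. The gap of a product is the smaller of the two gaps. Iterate until the rectangles have bounded size. The exponents sum to $O(r)$.
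\end{proof}

\section{Relaxation after changing a single edge}\label{sec:edge}

In this section $q>4$ is real, and $\cE$ denotes the Dirichlet form of FK dynamics. Let $\Lambda=\llb0,n\rrb^2$, with edge set $E$. Write its boundary cycle as $v_0,v_1,\dots,v_{4n}=v_0$, and set $e_j=v_{j-1}v_j$. For $0\le j\le4n$, let $W_j$ be the arc $v_j,\dots,v_{4n}$, and let $\bp^j$ equal $1$ on the edges of $W_j$ and $p_c$ elsewhere. Thus $\pi_{\bp^0}$ is the wired measure, $\pi_{\bp^{4n}}$ is the free measure, and the others have Dobrushin boundary conditions.

\subsection*{Proof idea}
Suppose that FK dynamics is in equilibrium and we change the parameter of one edge. The old measure then has a monotone density $h$ with respect to the new one. Since $\Var(P_th)=\Cov(P_{2t}h,h)$ and $\cE(P_{2t}h)=O(1/t)$, it is enough to bound $\Cov(F,h)$ by a polynomial multiple of $\sqrt{\cE(F)}$, and only for monotone $F$. When there is no interface, this follows from exponential decay. When there is one, a single edge can affect the entire interface, and we use the parafermionic identity instead.

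\subsection{Measures with no interface}

\begin{lemma}\label{lem:local}
Let $\bp\le p_c$ on a finite subgraph of $\Z^2$. For every edge $e$, every function $F$ and every integer $s\ge1$,
\[
|\Cov_{\pi_\bp}(F,\omega_e)|\le e^{Cs}\sqrt{\cE(F)}+Ce^{-cs}\|F\|_\infty\,.
\]
The same holds on $\Lambda$ if $\bp$ takes values in $\{p_c,1\}$ and the boundary cycle is pinned.
\end{lemma}

\begin{proof}
The second statement is dual to the first. For the first, we may assume $p_e>0$. Let $B$ be the box of vertices within distance $s$ of an endpoint of $e$, and let $\cF$ be generated by the edges not contained in $B$. Then
\[
\Cov(F,\omega_e)=\E\Cov(F,\omega_e\mid\cF)+\Cov\big(F,\E[\omega_e\mid\cF]\big)\,.
\]
The first term is at most $\sqrt{\E\Var(F\mid\cF)}\le e^{Cs}\sqrt{\cE(F)}$ in absolute value, by Lemma~\ref{lem:small}.

The second term is at most $\|F\|_\infty$ times the total variation distance on $\cF$ between $\pi_\bp(\cdot\mid\omega_e=1)$ and $\pi_\bp(\cdot\mid\omega_e=0)$. Couple these two measures monotonically while revealing the cluster of $e$ in the larger configuration. The edges leaving this cluster are closed in both configurations, so the two can be completed identically. They then agree outside $B$ unless the cluster reaches distance $s$ from $e$. By Theorem~\ref{thm:decay}, this has probability at most $Ce^{-cs}$.
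\end{proof}

\subsection{Dobrushin boundary conditions}\label{sub:parafermion}
For an edge $f$, let $A_f$ be the decreasing event that the endpoints of $f$ are not connected in $\omega\setminus f$.

\begin{proposition}\label{prop:interface}
Let $1\le j\le 4n$. Under $\pi_{\bp^j}$, for every increasing function $F$, every vertex $v$ of the boundary cycle and every edge $f$ of $W_j$,
\[
\big|\Cov(F,\one\{v\leftrightarrow W_j\})\big|\lesssim n^C\sqrt{\cE(F)}\,,\qquad
\big|\Cov(F,\one_{A_f})\big|\lesssim n^C\sqrt{\cE(F)}\,.
\]
\end{proposition}

We use the loop representation. Write $W=W_j$, and regard all edges of $\Z^2$ outside $E$ as closed. A \emph{corner} is a pair formed by a vertex and an adjacent face. We draw it as the segment joining the midpoints of the two edges incident to both, oriented counterclockwise around the vertex. The corners link up into loops by turning left at the midpoint of each closed edge and right at the midpoint of each open edge.

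Once its turns are rounded, each loop is a simple curve with a cluster on its left and a dual cluster on its right. The outer boundary of a cluster runs counterclockwise and has four more left turns than right turns. An inner boundary runs clockwise and has four fewer.

Let $\Gamma$ be the outer boundary of the cluster of $W$. It consists of the corners whose vertex is connected to $W$ and whose face lies in the infinite dual cluster. Fix an edge joining $v_0$ to $\Z^2\setminus\Lambda$. The loop $\Gamma$ always passes through the midpoint of this edge, and we list its corners $c_0,\dots,c_{L-1}$ starting from there. Let $w_i$ be the number of left turns minus the number of right turns between $c_0$ and $c_i$. Then $w_0=0$, and $w_L=4$ on returning to $c_0$. Set $w^*=\max_i|w_i|$.

Since $q>4$, there is a real number $z>1$ with
\[
z+z^{-1}=\sqrt q\,.
\]
We defer the proof of the following bound to \S\ref{sub:winding}.

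\begin{lemma}\label{lem:winding}
For all $1\le j\le4n$ we have $\E_{\pi_{\bp^j}}[z^{2w^*}]\lesssim n^C$.
\end{lemma}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:interface}}}]
Assign the increment $z^{w_{i+1}}-z^{w_i}$ to the edge at whose midpoint $c_i$ ends. Let $D_f$ be the sum of the increments assigned to $f$. There are at most two of them, so $|D_f|\le2z^{w^*}$. The increments telescope, so in every configuration
\begin{equation}\label{eq:telescope}
z^4-1=\sum_{f\in E\setminus W}D_f+\mathcal V\,,\qquad\text{where}\quad \mathcal V=\sum_{f\notin E}D_f+\sum_{f\in W}D_f\,.
\end{equation}

\smallskip\noindent\emph{(i) The unpinned edges.} We claim that
\begin{equation}\label{eq:meanzero}
\E[D_f\mid\omega^f]=0\qquad\text{for every }f\in E\setminus W\,.
\end{equation}
Fix $\omega^f$. Up to its first arrival at $f$, the loop $\Gamma$ does not depend on $\omega_f$. If it never arrives, then $D_f=0$ for both values of $\omega_f$. Otherwise, let $w$ be the value of $w_i$ on arrival. There are two cases.

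Suppose first that the endpoints of $f$ are not connected in $\omega\setminus f$. The conditional odds of closed to open are then $\sqrt q:1$. If $f$ is closed, $\Gamma$ turns left and does not return to $f$, and the other strand at $f$ belongs to the outer boundary of another cluster. If $f$ is open, $\Gamma$ turns right, follows that outer boundary with a net count of $+3$ turns, and turns right again. The count passes through $w-1$, $w+2$ and $w+1$. Hence the conditional mean of $D_f$ is proportional to
\[
\sqrt q\,(z-1)+(z^{-1}-1)+(z-z^2)=(z-1)\big(\sqrt q-z^{-1}-z\big)=0\,.
\]

Suppose next that the endpoints are connected in $\omega\setminus f$. The odds of open to closed are now $\sqrt q:1$. If $f$ is open, $\Gamma$ turns right and does not return to $f$. As $f$ lies on an open cycle, the other strand at $f$ belongs to an inner boundary. If $f$ is closed, $\Gamma$ turns left, follows that inner boundary with a net count of $-3$, and turns left again. The count passes through $w+1$, $w-2$ and $w-1$. The same computation with $z^{-1}$ in place of $z$ gives zero, which proves~\eqref{eq:meanzero}.

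In both cases the count after the last visit to $f$ is the same for the two values of $\omega_f$. So we have also shown that
\begin{equation}\label{eq:invariant}
\text{flipping $f\in E\setminus W$ preserves the count at every corner that stays on $\Gamma$.}
\end{equation}

\smallskip\noindent\emph{(ii) The boundary terms.} An edge $f\notin E$ can be visited only if it joins a boundary vertex $v$ to $\Z^2\setminus\Lambda$. Then $\Gamma$ turns left at $f$ once if $v\leftrightarrow W$, and otherwise does not visit $f$. The event $\{v\leftrightarrow W\}$ is increasing, so from any configuration in it we can open all remaining edges one at a time without leaving it. By~\eqref{eq:invariant}, the count at this turn equals its value in the fully open configuration. There $\Gamma$ runs around the square, so the count is bounded by an absolute constant.

At an edge $f\in W$ there are two strands, both turning right. The one outside $\Lambda$ always belongs to $\Gamma$, and by~\eqref{eq:invariant} it contributes a constant. The one inside belongs to $\Gamma$ exactly when the inner face of $f$ lies in the infinite dual cluster, which is the event $A_f$. This event is decreasing, so the count at this turn equals its value when all unpinned edges are closed. There $\Gamma$ runs around the arc $W$, and the count is again bounded by an absolute constant.

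Since $z>1$, left turns contribute positive increments and right turns contribute negative ones. Therefore
\[
\mathcal V=\text{const}+\sum_{v}a_v\one\{v\leftrightarrow W\}-\sum_{f\in W}b_f\one_{A_f}\,,
\]
where $v$ runs over the boundary cycle, and the coefficients are deterministic and satisfy $a_v,b_f\ge c>0$. Thus $\mathcal V$ is a sum of increasing functions.

\smallskip\noindent\emph{(iii) Conclusion.} By~\eqref{eq:telescope}, \eqref{eq:meanzero}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:winding},
\[
\Cov(F,\mathcal V)=-\sum_{f\in E\setminus W}\E\big[(F-\E[F\mid\omega^f])\,D_f\big]
\le\sqrt{\cE(F)}\,\Big(\sum_{f\in E\setminus W}\E D_f^2\Big)^{1/2}\lesssim n^C\sqrt{\cE(F)}\,.
\]
By the FKG inequality, each term of $\mathcal V$ has nonnegative covariance with the increasing function $F$. Each of these covariances is therefore at most $\Cov(F,\mathcal V)$.
\end{proof}

\subsection{The winding of the interface}\label{sub:winding}
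The loop $\Gamma$ can wind many times only by crossing some annulus many times, and this produces many distinct long clusters in that annulus.

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:winding}}}]
For a point $x$ of the plane and $r>0$, consider the subarcs of $\Gamma$ that start within Euclidean distance $2r$ of $x$ and end at Euclidean distance at least $r/2$ from their starting point. Let $N_r(x)$ be the largest number of such subarcs with disjoint interiors.

\smallskip\noindent\emph{(i) A tail bound.} We claim that there are $A,r_1,c_1>0$ such that
\begin{equation}\label{eq:strands}
\pi_{\bp^j}(N_r(x)\ge k)\le e^{-c_1kr}\qquad\text{for all }k\ge A\text{ and }r\ge r_1\,.
\end{equation}
Cover the disk of radius $2r$ around $x$ by a bounded number of squares $Q$ of side $r/100$. Let $Q'$ be the square of side $r/10$ concentric with $Q$, and let $H$ be the subgraph of $\Lambda$ induced by the annulus $Q'\setminus Q$. If $N_r(x)\ge k$, then one of these annuli is crossed by $k'\ge ck$ disjoint subarcs of $\Gamma$. These cut the annulus into sectors, which open paths in $H$ cannot join. Along the left side of each crossing runs an open path of $H$ with diameter at least $r/30$. Each sector borders at most two crossings. So the restriction of $\omega$ to $H$ has at least $k'/2$ clusters of diameter at least $r/30$.

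Let us bound the probability of having $m>10$ such clusters. Given the edges outside $H$, the law on $H$ has density at most $q^{Cr}$ with respect to the FK measure on the graph $H$ itself, since $H$ has $O(r)$ vertices incident to other edges of $\Lambda$. Work under the latter measure. The arc $W$ consists of at most five straight segments, each of which meets the annulus in at most two pieces. So at most $10$ clusters contain pinned edges, and we reveal these first. Then choose one vertex in each of $m-10$ further clusters, and reveal their clusters in turn. At each stage the unrevealed edges are dominated by $\pi^0$. By Theorem~\ref{thm:decay}, the probability in question is at most
\[
q^{Cr}\big(r^2e^{-cr/60}\big)^{m-10}\,.
\]
This is at most $e^{-c'mr}$ once $m$ and $r$ are large, and~\eqref{eq:strands} follows.

\smallskip\noindent\emph{(ii) From windings to crossings.} Let $r_0\ge r_1$ be a large constant, and let $x$ be the midpoint of $c_i$. Let $\gamma:[0,1]\to\mathbb C$ be the arc of $\Gamma$ from its starting point to $x$. For a simple arc, the total turning equals the change in $\arg(\gamma(t)-\gamma(0))$ plus the change in $\arg(\gamma(1)-\gamma(t))$ over $0<t<1$ (this is Hopf's secant formula~\cite{Ho}). The first change is at most $\pi$ in absolute value, because $\gamma(0)$ lies on the boundary of the convex set $[-\frac12,n+\frac12]^2$, which contains $\gamma$.

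To bound the second change, cut $\gamma$ into consecutive pieces. A piece that starts at distance $\rho$ from $x$ ends when it has moved a distance $\max(\rho,r_0)/2$, or when it reaches $x$. A piece with $\rho\ge r_0$ changes the argument by at most $\pi/6$. It is one of the subarcs counted by $N_r(x)$, where $r=2^\ell r_0$ satisfies $r\le\rho<2r$. The pieces with $\rho<r_0$ use a bounded number of corners altogether, and so contribute a bounded amount. Hence
\begin{equation}\label{eq:wN}
2|w_i|\le C+\sum_{\ell=0}^{\ell_*}N_{2^\ell r_0}(x)\,,\qquad\text{where }\ell_*\le \log_2 n+C\,.
\end{equation}

\smallskip\noindent\emph{(iii) Summing over scales.} Let $\theta_\ell=2^{-\ell-1}$, so that $\sum_\ell\theta_\ell\le1$. For $r=2^\ell r_0$ we have $(\log z)/\theta_\ell\le c_1r/2$, provided $r_0$ is large. Then~\eqref{eq:strands} gives $\E z^{N_r(x)/\theta_\ell}\le2z^{A/\theta_\ell}$ for every fixed $x$. By H\"older's inequality,
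\[
\E\Big[z^{\sum_{\ell\le\ell_*}N_{2^\ell r_0}(x)}\Big]\le\prod_{\ell\le\ell_*}2^{\theta_\ell}z^{A}\lesssim n^C\,.
\]
The lemma follows from~\eqref{eq:wN} by summing over the $O(n^2)$ possible points $x$.
\end{proof}

\subsection{One annealing step}
From now on $n$ is large, and we set
\[
\eta=n^{-10}\,,\qquad D=q/\eta\,.
\]
Call a pair $(\bp,\bp')$ of parameter vectors on $E$ a \emph{step} if they differ in at most one edge $e$ and one of the following holds:
\begin{enumerate}[(a)]
\item $\bp'\le p_c$, and either $p'_e\ge\eta$ or $p_e=0$;
\item $\bp'$ takes values in $\{p_c,1\}$, it pins the boundary cycle, and $p'_e=p_c$;
\item $(\bp,\bp')=(\bp^{j-1},\bp^j)$ for some $1\le j\le4n$;
\item $(\bp,\bp')=(\bp^{j+1},\bp^j)$ for some $1\le j<4n$.
\end{enumerate}
To \emph{perform} the step is to run FK dynamics with parameters $\bp'$ for time $\tau$. In case~(d), we first open the newly pinned edge $e$.

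\begin{corollary}\label{cor:step}
There exists $C_0$ such that the following holds with $\tau=n^{C_0}$. If a step $(\bp,\bp')$ is performed starting from $\pi_\bp$, then at all times during the step the law has density at most $D$ with respect to $\pi_{\bp'}$. At the end of the step it is within $\eta$ of $\pi_{\bp'}$ in total variation.
\end{corollary}

\begin{proof}
We may assume $\bp\ne\bp'$. All expectations are with respect to $\pi_{\bp'}$. Let $h$ be the density at the start of the run. In cases (a)--(c), $h$ is a function of $\omega_e$, and each value of $\omega_e$ that has positive probability under $\pi_\bp$ has probability at least $\eta/q$ under $\pi_{\bp'}$. In case~(d), $h$ is proportional to $p_c+(1-p_c)q^{\one_{A_e}}$. So in all cases $h$ is monotone and $0\le h\le D$. The density at time $t$ is $P_th$, which is also at most $D$.

We claim that for some $K\le n^C$ and all increasing $F$,
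\begin{equation}\label{eq:covh}
|\Cov(F,h)|\le K\sqrt{\cE(F)}+\frac{\eta^2}{2D}\|F\|_\infty\,.
\end{equation}
In cases (a) and (b) this is Lemma~\ref{lem:local}, with $s$ a large multiple of $\log n$. In case~(d) it is Proposition~\ref{prop:interface}. In case~(c) we have $e=v_{j-1}v_j$ with $v_j\in W_j$. Let $I=\one\{v_{j-1}\leftrightarrow W_j\}$ and $J=1-\one_{A_e}$. Then
\[
\E[\omega_e\mid\omega^e]=\hat p_c+(p_c-\hat p_c)J\,,\qquad \E[I\mid\omega^e]=\hat p_c+(1-\hat p_c)J\,.
\]
With $\kappa=(p_c-\hat p_c)/(1-\hat p_c)\in[0,1]$, the conditional mean of $\omega_e-\kappa I$ given $\omega^e$ is constant. Hence $|\Cov(F,\omega_e-\kappa I)|\le\sqrt{\cE(F)}$, and~\eqref{eq:covh} again follows from Proposition~\ref{prop:interface}.

One of $\pm P_{2\tau}h$ is increasing, and $\cE(P_{2\tau}h)\le D^2/\tau$ by the spectral theorem. So~\eqref{eq:covh} gives
\[
\Var(P_\tau h)=\Cov(P_{2\tau}h,h)\le KD\tau^{-1/2}+\eta^2/2\,.
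\]
This is at most $\eta^2$ once $\tau\ge(2KD/\eta^2)^2$, and the total variation distance is at most $\sqrt{\Var(P_\tau h)}$.
\end{proof}

Markov kernels do not increase total variation distance. So if $k$ consecutive steps are performed starting from equilibrium, the final law is within $k\eta$ of the final FK measure.

\section{Upper bounds under free boundary conditions}\label{sec:free}

We now prove Theorem~\ref{thm:free}. The connected components of $G$ evolve independently, so we may assume that $G$ is connected. It then fits in a translate of $\Lambda=\llb0,n\rrb^2$ for some large $n\lesssim N$. Give the other edges of $\Lambda$ coupling zero, which only adds independent spins. It thus suffices to treat $\Lambda$ with arbitrary parameters $\bp\le p_c$. Let $\nu$ be the corresponding Edwards--Sokal measure.

\subsection{A local dynamics on spins and edges}
Let $s=\lceil C_1\log n\rceil$, where $C_1$ will be chosen large compared with $C_0$. For $e=xy\in E$, let $B_e$ be the set of vertices of $\Lambda$ within distance $s$ of $x$ or $y$. The \emph{auxiliary chain} is the heat-bath chain for $\nu$ which, at rate $1$ for each $e$, resamples $\omega_e$ together with the colors in $B_e$.

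Call a cluster \emph{loose} if it is contained in $B_e$. Every other cluster has its color fixed by the conditioning. Summing over the colors of the loose clusters shows that the update opens $e$ with probability
\begin{equation}\label{eq:rule}
\begin{cases}
p_e&\text{if $x\leftrightarrow y$ in $\omega\setminus e$}\,,\\
\hat p_e&\text{if not, and the cluster of $x$ or of $y$ in $\omega\setminus e$ is loose}\,,\\
p_e\one\{\sigma_x=\sigma_y\}&\text{otherwise}\,.
\end{cases}
\end{equation}
After that, the clusters of the new configuration that are contained in $B_e$ receive independent uniform colors. Only the third line of~\eqref{eq:rule} differs from FK dynamics.

We include the auxiliary chain in the grand coupling. For the colors, each ring also carries a fresh uniform color for every vertex, and a recolored cluster takes the fresh color of its lexicographically first vertex.

\begin{proposition}\label{prop:aux}
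There is a time $T\le n^C$ such that, with probability $1-o(1)$, the copies of the auxiliary chain started from all initial states agree at time $T$.
\end{proposition}

\begin{proof}
We use two FK processes $\omega^+_t$ and $\omega^-_t$, driven by the same clocks and uniform variables. The process $\omega^+$ starts with every edge open and pinned. It performs steps in four stages.
\begin{enumerate}[I.]
\item Lower the parameters of the edges off the boundary cycle from $1$ to $p_c$, in an order that keeps the set of pinned edges connected. These are steps of type~(b), and they end at $\bp^0$.
\item Pass through $\bp^1,\dots,\bp^{4n}$. These are steps of type~(c).
\item Lower the parameter of each edge $e$ from $p_c$ to $\max(p_e,\eta)$. These are steps of type~(a).
\item Perform one more step, with no change of parameters.
\end{enumerate}
There are $M=2|E|+1$ steps in all, and we set $T=M\tau$. The process $\omega^-$ starts with every edge closed and all parameters equal to $0$. During Stage~III it raises the parameter of each edge $e$ from $0$ to $p_e$, by steps of type~(a). Monotonicity gives $\omega^-_t\le\omega^+_t$ for all $t$.

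\smallskip\noindent\emph{(i) Large clusters of $\omega^+$ contain the pinned edges.} Call a ring at $e$ \emph{bad} if $e$ is not pinned in $\omega^+$ at that time and $\omega^+\setminus e$ has a cluster of diameter at least $s$ with no pinned edge. Every parameter vector used by $\omega^+$ satisfies the hypothesis of~\eqref{eq:detached}. An unpinned edge is closed with conditional probability at least $1-p_c$. So in equilibrium, a ring is bad with probability $\lesssim n^2e^{-cs}$.

At the start of each step, the law of $\omega^+$ is within $M\eta$ of the previous FK measure. Corollary~\ref{cor:step} and a union bound therefore give
\[
\P(\text{some ring in $[0,T]$ is bad})\lesssim M\big(M\eta+D\,\tau|E|\,n^2e^{-cs}\big)\,.
\]
This is $o(1)$ if $C_1$ is large enough. Assume from now on that no ring is bad.

\smallskip\noindent\emph{(ii) Domination from above.} Let $(\sigma_t,\omega_t)$ be any copy of the auxiliary chain. We show by induction over the rings that $\omega_t\le\omega_t^+$ on $[0,T]$. Consider a ring at $e=xy$, and note that the current parameter of $e$ in $\omega^+$ is at least $p_e$.

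If $e$ is pinned in $\omega^+$, or if $x\leftrightarrow y$ in $\omega^+\setminus e$, then $\omega^+$ opens $e$ with probability at least $p_e$. This is at least every value in~\eqref{eq:rule}. Otherwise, $x$ and $y$ lie in distinct clusters of $\omega^+\setminus e$. The pinned edges are connected, so one of these two clusters contains none of them. As the ring is not bad, that cluster is contained in $B_e$. Since $\omega\le\omega^+$, the second line of~\eqref{eq:rule} applies, while $\omega^+$ opens $e$ with probability at least $\hat p_e$. In each case the order is preserved.

\smallskip\noindent\emph{(iii) The edges coalesce.} In Stages III and IV no edge is pinned. So at each ring, all clusters of $\omega\setminus e\le\omega^+\setminus e$ have diameter less than $s$, and those of $x$ and $y$ are loose. The third line of~\eqref{eq:rule} is then never used, and $\omega_t$ follows FK dynamics with parameters $\bp$. Since $\omega^-$ is empty at the start of Stage~III, we get $\omega^-_t\le\omega_t\le\omega^+_t$ on $[0,T]$.

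At the end of Stage~III, the laws of $\omega^-$ and $\omega^+$ are within $M\eta$ of $\pi_\bp$ and $\pi_{\max(\bp,\eta)}$, respectively. Changing one parameter by at most $\eta$ changes the probability that this edge is open by at most $q\eta$, and leaves the conditional law of the other edges unchanged. So these two measures are within $q|E|\eta$ of each other. As $\omega^-\le\omega^+$, at that time
\[
\P(\omega^-\ne\omega^+)\le\E|\omega^+|-\E|\omega^-|\le|E|\,(2M+q|E|)\,\eta=o(1)\,.
\]

\smallskip\noindent\emph{(iv) The colors coalesce.} Suppose $\omega^-=\omega^+$ at the end of Stage~III. Then all copies have the same edges at that time. They keep the same edges in Stage~IV, since they all follow FK dynamics. They therefore recolor the same clusters with the same colors. At each ring, the clusters containing the endpoints of the ringing edge are among those recolored. With probability $1-o(1)$ every edge rings during Stage~IV, and then all colors agree at time $T$.
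\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}
By Proposition~\ref{prop:aux}, the auxiliary chain has gap at least $(\log2)/T$. Apply its Poincar\'e inequality to a function $F$ of the colors alone. Using~\eqref{eq:more} and then Lemma~\ref{lem:small} in each box $B_e$, we obtain
\begin{align*}
\Var(F)&\lesssim T\sum_{e}\E\Var\big(F\mid\omega^e,\sigma_{\Lambda\setminus B_e}\big)
\le T\sum_{e}\E\Var\big(F\mid\sigma_{\Lambda\setminus B_e}\big)\\
&\le Te^{Cs}\sum_e\sum_{v\in B_e}\E\Var(F\mid\sigma^v)
\lesssim Te^{Cs}s^2\sum_v\E\Var(F\mid\sigma^v)\,.
\end{align*}
Since $s=O(\log n)$, the prefactor is polynomial in $n$. \qed

\section{Other boundary conditions and infinite volume}

\subsection{Comparison with Swendsen--Wang dynamics}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:compare}}}]
Let $F$ be a function of the colors, and let $\cC$ be the $\sigma$-field generated by the clusters of the frozen vertices. All edges leaving these clusters are closed. So given $\cC$, the remaining colors follow the Potts model with free boundary conditions on an induced subgraph of $G$. Theorem~\ref{thm:free} applies to this subgraph. Together with two uses of~\eqref{eq:more}, it gives
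\[
\E\Var(F\mid\omega)\le\E\Var(F\mid\cC)\lesssim N^C\sum_v\E\Var(F\mid\cC,\sigma^v)\le N^C\sum_v\E\Var(F\mid\sigma^v)\,.
\]
This is the upper bound on $\gap_\sw$.

The lower bound is elementary (cf.~\cite{Ul13}). Given $\sigma$, an unfrozen vertex $v$ is isolated in $\omega$ with probability at least $e^{-4\beta_c}$. On that event its color is uniform given $(\omega,\sigma^v)$. Therefore
\[
\E\Var(F\mid\omega)\ge\E\Var(F\mid\omega,\sigma^v)\ge q^{-1}e^{-4\beta_c}\,\E\Var(F\mid\sigma^v)\,,
\]
and it remains to average over $v$.
\end{proof}

\subsection{Monochromatic and Dobrushin boundary conditions}
We first record the bounds for FK dynamics, for which $q$ need not be an integer.

\begin{proposition}\label{prop:fk}
Let $q>4$ be real. FK dynamics has inverse gap $\lesssim N^C$ on every subgraph of $\Z^2$ with $N$ vertices and parameters $\bp\le p_c$. It has inverse gap $\lesssim n^C$ on $\Lambda$ with parameters $\bp^j$, for every $1\le j\le4n$.
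\end{proposition}

\begin{proof}
For the first statement, reduce to $\Lambda$ as in \S\ref{sec:free}. By monotonicity, every copy of FK dynamics lies between the processes $\omega^-$ and $\omega^+$ from the proof of Proposition~\ref{prop:aux}. These agree at the end of Stage~III with probability $1-o(1)$.

For the second statement, stop changing the parameters of $\omega^+$ once they reach $\bp^j$. Let $\omega^-$ raise all its parameters from $0$ to $p_c$ by steps of type~(a), pass from $\bp^{4n}$ to $\bp^j$ by steps of type~(d), and then keep its parameters fixed. Every copy of FK dynamics with parameters $\bp^j$ again lies between $\omega^-$ and $\omega^+$. At time $M\tau$ both have laws within $M\eta$ of $\pi_{\bp^j}$, so they differ with probability at most $2|E|M\eta=o(1)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:bc}}}]
Discard the edges between frozen vertices, which play no role. In case~(i), the FK marginal is the wired measure, whose dual is the FK measure at $p_c$ on a subgraph of the dual lattice with $O(N)$ vertices. In case~(ii), label the boundary cycle so that the frozen arc is some $W_j$ with $j\ge1$. The FK marginal is then $\pi_{\bp^j}$. In both cases FK dynamics has inverse gap $\lesssim N^C$, by Proposition~\ref{prop:fk}.

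We pass to Swendsen--Wang dynamics as in~\cite{Ul14}. It has the same nonzero eigenvalues as the chain on edges that performs the two half-steps in the opposite order. The Dirichlet form of that chain is $\E\Var(g\mid\sigma)$, for functions $g$ of $\omega$. Given $\omega^e$, the endpoints of $e$ have the same color with probability at least $1/q$, and in that case $\omega_e$ is Bernoulli$(p_c)$ given $(\sigma,\omega^e)$. So for every $e$,
\[
\E\Var(g\mid\sigma)\ge\E\Var(g\mid\sigma,\omega^e)\gtrsim\E\Var(g\mid\omega^e)\,.
\]
Averaging over $e$ gives $\gap_\sw^{-1}\lesssim N^{C+1}$, and Theorem~\ref{thm:compare} completes the proof.
\end{proof}

\subsection{The disordered phase in infinite volume}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:infinite}}}]
Let $\nu$ be the Edwards--Sokal measure on $\Z^2$ with spin marginal $\mu_\beta^0$. Its edge marginal is dominated by $\pi^0$. Here $\cE$ denotes the Dirichlet form of Glauber dynamics on $\Z^2$. Fix $t\ge1$ and an integer $1\le s\le t$, and let $F=P_uf$ for some $u\le t$.

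For $i=0,1,2$, let $L_i$ be the grid of vertices having a coordinate congruent to $20is$ modulo $60s$. Let $Q_i$ be the conditional expectation given the clusters that meet $L_i$, with their edges and colors. Under this conditioning, the rest of the configuration is a product of Edwards--Sokal measures with free boundary conditions, on subgraphs with $O(s^2)$ vertices each. By Theorem~\ref{thm:free}, tensorization and~\eqref{eq:more}, we have $\|F-Q_iF\|_2^2\lesssim s^C\cE(F)$. As the $Q_i$ are contractions,
\begin{equation}\label{eq:three}
\Var(F)\lesssim s^C\cE(F)+\Var(Q_0Q_1Q_2F)\,.
\end{equation}

To bound the last term, take two independent samples of $\nu$ and apply to each the resampling kernels $Q_0,Q_1,Q_2$ in turn, coupled as follows. Before applying $Q_i$, let $S$ be the set of vertices at which the color or an incident edge differs between the two copies. Let $U$ and $U'$ be the sets of vertices to be resampled in the two copies. The parts that are not resampled can differ only within clusters that meet both $S$ and $L_i$, and these clusters cover $U\triangle U'$. Dominate both new FK configurations by an FK configuration on $U\cup U'$, and reveal its clusters that meet $U\triangle U'$. Outside those clusters, the two copies can be given the same edges and the same colors.

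Suppose all the clusters involved have diameter less than $s$. Then the new set of disagreements lies within distance $2s$ of both $S$ and $L_i$. After the three rounds, a disagreement would lie within distance $6s$ of each of $L_0,L_1,L_2$. This is impossible: two of the three nearby grid lines would be parallel, and parallel lines are at least $20s$ apart. Every FK configuration used above is dominated by $\pi^0$. So by Theorem~\ref{thm:decay}, for $R\ge s$ the two final configurations agree on $\llb-R,R\rrb^2$ except with probability $\lesssim R^2e^{-cs}$.

By the finite speed of propagation of Glauber dynamics, we may choose $R\le C_ft$ so that $F$ changes by at most $C_fe^{-t}$ when colors outside $\llb-R,R\rrb^2$ are changed. Hence $\Var(Q_0Q_1Q_2F)\le C_ft^2e^{-cs}$. Since $\frac{d}{du}\Var(P_uf)=-2\cE(P_uf)$, integrating~\eqref{eq:three} over $u\in[0,t]$ yields
\[
\Var(P_tf)\le C_f\big(e^{-ct/s^C}+t^2e^{-cs}\big)\,.
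\]
Taking $s=\lfloor t^{1/(C+1)}\rfloor$ proves the theorem for any $\alpha<1/(C+1)$.
\end{proof}

\end{document}
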